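\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title{Test ideals of $F$-rational rings are not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

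\begin{abstract}
We prove that for no prime $p$ is there an algorithm which computes the test
ideals of finitely generated $\F_p$-algebras. The failure occurs already for
graded $F$-rational isolated singularities. These rings are Cohen--Macaulay and
their parameter test ideal is the unit ideal, yet one cannot decide whether
their test ideal is the maximal ideal.

It follows that one cannot decide whether a given element is a test element, or
whether a given submodule of the injective hull of the residue field is
preserved by all Frobenius actions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $R$ be a Noetherian domain of prime characteristic $p$. The \emph{tight
closure} $I^*$ of an ideal $I$ consists of the elements $a$ for which some
$c\neq0$ satisfies $ca^q\in I^{[q]}$ for all powers $q$ of $p$ \cite{HH}. The
multipliers $c$ which serve all $I$ and all $a$ at once are the \emph{test
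elements}. Together with $0$ they form the \emph{test ideal}
\[
\tau(R)=\bigcap_I\,(I:I^*).
\]
Thus tight closure is trivial exactly when $\tau(R)=R$. If $R$ is graded with
homogeneous maximal ideal $\m$, the next simplest possibility is $\tau(R)=\m$.
Restricting to parameter ideals gives the \emph{parameter test ideal}, which is
the unit ideal exactly when $R$ is \emph{$F$-rational}.

Katzman \cite{K} found an algorithm for parameter test ideals of
Cohen--Macaulay rings, under an injectivity hypothesis; see \cite{KMVZ} for
later extensions. In a Gorenstein ring this computes $\tau(R)$, and the method
has been developed and implemented for all $\Q$-Gorenstein rings \cite{TI}.
Beyond that case one has only a sequence of approximations to $\tau(R)$ from
below, with no rule for stopping \cite{TI}. There has been progress on the
structure of these ideals. Schwede wrote the test ideal as a finite sum of test
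ideals of $\Q$-Gorenstein pairs \cite{Sch}, and Ajit has recently shown that
one pair is enough \cite{A2}. These results do not tell us how to find the
pairs.

The aim of this paper is to show that no algorithm exists. We fix any prime $p$
and attach to each Turing machine, by an effective construction, a positively
graded $F$-rational domain $R$ over $\F_p$ with an isolated singularity and with
$R_1\ne0$, such that
\[
\tau(R)=\begin{cases}
R_{\geq1}&\text{if the machine halts,}\\
R_{\geq2}&\text{if it does not.}
\end{cases}
\]
This is Theorem \ref{thm:main}. Katzman's theorem therefore has no counterpart
for test ideals, even among rings whose parameter test ideal is trivial. We
should say at once what we do not prove. The introduction of \cite{K} points
out the lack of an algorithm for deciding whether $\tau(R)=R$. We show that
$\tau(R)=\m$ is undecidable, but the question for $\tau(R)=R$ remains open.
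Also, the dimensions of our rings are not bounded.

The proof has two halves. In sections \ref{sec:graded} and \ref{sec:ring} we
build a ring whose test ideal is $\m$ if and only if a given divisor $L$ is
big. The link between Frobenius maps on cones and positivity of divisors goes
back to Watanabe \cite{W2}, and Urbinati \cite{U} and Ajit \cite{A1} used
pseudo-effective thresholds on cones to produce irrational jumping numbers. Our
difficulty is that $L$ may be big by an uncomputably small margin, so that its
sections give no control over the trace of Frobenius. We obtain that control
from a universal member of a linear system, in the spirit of the generic linear
combinations of \cite{HTW}.

Sections \ref{sec:tag}--\ref{sec:variety} supply Frobenius split varieties in
characteristic $p$ to which this construction can be applied. We encode a
computation as the fixed point of an order-reversing map of the line. Such a
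fixed point can be detected by a convex condition, through the quadratic form
which Mess \cite{Me} used to study graphs of circle homeomorphisms. The
relevant convex cone is modelled on Kac's imaginary cone \cite[Chapter 5]{Kac}.
We realize its reflections by birational maps of a torus. These maps are
products of cluster mutations \cite{GHK}, and the use of reflection groups to
control divisors on blow-ups follows Mukai \cite{Mu}. Section \ref{sec:main}
contains the main theorem and its applications.

\section{Frobenius maps on graded rings}\label{sec:graded}

\emph{Throughout the paper $p$ is a fixed prime, $q=p^e$, and varieties are
geometrically integral over $\F_p$.}

An additive map $\phi:R\to R$ is \emph{$p^{-e}$-linear} if
$\phi(a^qc)=a\phi(c)$ for all $a,c\in R$. We call an ideal \emph{stable} if
every $p^{-e}$-linear map, for every $e\geq1$, takes it into itself. The
following description combines the standard properties of the big test ideal
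\cite{LS2,Sch} with the theorem of Lyubeznik and Smith that in graded rings it
equals the test ideal \cite{LS1}.

\begin{thm}\label{thm:tau}
Let $R$ be a positively graded domain, finitely generated over $R_0=\F_p$. Then
$\tau(R)$ is the smallest nonzero stable ideal. It annihilates the tight
closure of zero in every $R$-module, and its zero set lies in the singular
locus of $R$.
\end{thm}

Let $Z$ be a smooth projective variety with canonical divisor $K_Z$. For a
divisor $P$ we regard $H^0(P)=H^0(Z,\cO_Z(P))$ as a space of rational
functions. The trace of Frobenius is a $p^{-e}$-linear map $\Tr^e$ on $\F_p(Z)$,
the $e$-th iterate of $\Tr=\Tr^1$, and it takes $\cO_Z(K_Z+qP)$ to
$\cO_Z(K_Z+P)$. We use the following standard facts (see
\cite[Chapter 1]{BK}).
\begin{itemize}
\item[(T1)] Every $p^{-e}$-linear map on $\F_p(Z)$ is $f\mapsto\Tr^e(hf)$ for a
unique $h$. It takes $\cO_Z(P')$ to $\cO_Z(K_Z+P)$ if and only if
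$h\in H^0(K_Z+qP-P')$.
\item[(T2)] For an effective divisor $C$ and $e\gg0$, the trace
$F^e_*\cO_Z(K_Z-C)\to\cO_Z(K_Z)$ is surjective.
\item[(T3)] If $Z$ is Frobenius split, then $\Tr^e H^0(K_Z+qP)=H^0(K_Z+P)$ for
all $P$. Moreover, for $P$ ample, $H^i(P)=0$ for $i>0$ and $H^i(-P)=0$ for
$i<\dim Z$.
\end{itemize}

Now let $\Theta\subset Z$ be a smooth prime divisor, and let
$D=G+\frac an\Theta$ be an ample $\Q$-divisor, where $G$ is integral and $a,n$
are coprime. Put
\[
R=\bigoplus_{i\geq0}H^0(\lfloor iD\rfloor)T^i,\qquad \m=R_{\geq1},\qquad
M_i=iD-K_Z-\tfrac{n-1}{n}\Theta .
\]
Note that $\lfloor iD\rfloor=K_Z+\lceil M_i\rceil$. The ring $R$ is a finitely
generated normal domain of dimension $\dim Z+1$, and
\begin{equation}\label{eq:lc}
H^{l+1}_\m(R)_i=H^l(Z,\cO_Z(\lfloor iD\rfloor))\qquad(l\geq1,\ i\in\Z),
\end{equation}
compatibly with Frobenius \cite{W1,W2}. The next proposition is essentially
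contained in these papers, but we need it in an explicit form.

\begin{prop}\label{prop:maps}
\begin{itemize}
\item[(a)] $R$ is regular away from $\m$.
\item[(b)] Every $p^{-e}$-linear map on $R$ is a sum of homogeneous ones. For
$i,j\geq0$, the maps $R_j\to R_i$ induced by homogeneous $p^{-e}$-linear maps
are exactly
\[
fT^j\longmapsto\Tr^e(hf)T^i,\qquad h\in H^0\bigl(K_Z+\lceil qM_i-jD\rceil\bigr).
\]
If a nonzero such $h$ exists, then $qM_i-M_j$ is $\Q$-linearly equivalent to an
effective divisor.
\end{itemize}
\end{prop}

\begin{proof}
The punctured spectrum of $R$ is the relative spectrum over $Z$ of
$\bigoplus_{i\in\Z}\cO_Z(\lfloor iD\rfloor)T^i$. Locally we may assume that
$G=0$ and $\Theta=\dv\theta$. Choose $l$ with $la\equiv1\pmod n$, and put
$u=\theta^{-a}T^n$ and $z=\theta^{-(la-1)/n}T^l$. The algebra is then
$\cO_Z[u^{\pm1},z]/(z^n-\theta u^l)$, which is regular because $\Theta$ is
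smooth and because it equals $\cO_Z[T^{\pm1}]$ away from $\Theta$. This proves
(a).

The first statement in (b) holds because Frobenius is finite on $R$. A
homogeneous map extends to $\F_p(Z)[T^{\pm1}]$. By (T1) it sends $fT^{ql+\nu}$
to $\Tr^e(hf)T^l$ for all $l$ and kills the other degrees, for some fixed $h$
and $\nu$. It takes degree $j$ to degree $i$ when $\nu=j-qi$. Since $D$ is
ample, the map preserves $R$ if and only if it takes
$\cO_Z(\lfloor(ql+\nu)D\rfloor)$ to $\cO_Z(K_Z+\lceil M_l\rceil)$ for all
$l\gg0$. By (T1), this says that $h$ is a section of
\[
K_Z+q\lceil M_l\rceil-\lfloor(ql+\nu)D\rfloor
=K_Z+\bigl\lceil q(\lceil M_l\rceil-M_l)+qM_i-jD\bigr\rceil
\]
for all $l\gg0$. This divisor is smallest when $M_l$ is integral, which happens
for infinitely many $l$ since $a$ and $n$ are coprime. Finally,
$K_Z+\lceil qM_i-jD\rceil\leq K_Z+\frac{n-1}n\Theta+qM_i-jD=qM_i-M_j$.
\end{proof}

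\section{A ring attached to a divisor}\label{sec:ring}

In this section we prove the following theorem. Varieties are given by
equations in a projective space. Linear systems, resolutions and the trace map
can then be computed with Gr\"obner bases.

\begin{thm}\label{thm:ring}
Let $X$ be a smooth projective Frobenius split variety of dimension $d\geq1$
with $H^i(X,\cO_X)=0$ for $i>0$, and let $L$ be an effective divisor on $X$.
One can compute a presentation of a positively graded $F$-rational domain $R$
over $\F_p$, with an isolated singularity and with $R_1\neq0$, such that
$\tau(R)=R_{\geq1}$ if $L$ is big and $\tau(R)=R_{\geq2}$ otherwise.
\end{thm}

\emph{For the rest of this section we fix $X$, $L$ and a very ample divisor $A$
on $X$.}

Compute the first $2d+1$ terms of a resolution of the ideal of the diagonal in
$X\times X$ by sums of the line bundles $\cO(-aA)\boxtimes\cO(-aA)$. Let
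$a_0\geq d$ bound the integers $a$ which occur. Call a $\Q$-divisor $P$ on $X$
\emph{large} if $P-a_0A$ is ample.

\begin{lem}\label{lem:large}
If $P$ and $P'$ are large integral divisors, then $P$ is globally generated and
$H^0(P)\cdot H^0(P')=H^0(P+P')$.
\end{lem}

\begin{proof}
By (T3), $H^i(P-iA)=0$ for $i>0$, so $P$ is $0$-regular and hence globally
generated. After twisting by $\cO(P)\boxtimes\cO(P')$, the terms of the
resolution have no higher cohomology, by (T3) and the K\"unneth formula. So the
twisted ideal of the diagonal has $H^1=0$.
\end{proof}

Compute a multiple $G$ of $A$ such that
\[
G,\qquad G+K_X,\qquad G-K_X,\qquad G-K_X-L-dA
\]
are all large. For an odd integer $r\geq3$ put
\[
Q=p^r,\qquad n=1+p+\dots+p^{r-1},\qquad B=n(G-K_X)-L .
\]
Then $n$ is odd, $Q-1=(p-1)n$, and $B$ is large.

\begin{lem}\label{lem:r}
\begin{itemize}
\item[(a)] $H^0((p-1)B)$ spans $\F_p(X)$ over $\F_p(X)^Q$.
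\item[(b)] For all sufficiently large $r$ and all nonzero $c\in H^0(G)$, we have
\[
\Tr^r\bigl(c\cdot H^0((p-1)B)\bigr)=H^0(G).
\]
\end{itemize}
\end{lem}

\begin{proof}
Since $A$ is very ample, $\F_p(X)$ has a $p$-basis consisting of $d$ ratios of
sections of $A$ with a common denominator. The monomials in this basis with
exponents less than $Q$ span $\F_p(X)$ over $\F_p(X)^Q$. Hence so does
$H^0(d(Q-1)A)$. The divisor
\[
(p-1)B-d(Q-1)A=(p-1)\bigl(n(G-K_X-L-dA)+(n-1)L\bigr)
\]
has a nonzero section, and (a) follows.

There are only finitely many $c$, so we may fix one. The divisor
$C=\dv c+G+(p-1)L$ is effective and independent of $r$, and
\[
c\cdot H^0((p-1)B)=H^0\bigl(K_X+Q(G-K_X)-C\bigr).
\]
Choose $e$ as in (T2) for $C$. For $r\gg0$, Serre vanishing shows that $\Tr^e$
maps this space onto $H^0(K_X+p^{r-e}(G-K_X))$. By (T3), $\Tr^{r-e}$ maps the
latter onto $H^0(G)$.
\end{proof}

The conclusion of (b) can be checked by linear algebra. We let $r$ be the first
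odd integer $r\geq3$ for which it holds. Let $f_0,\dots,f_N$ be a basis of
$H^0(B)$, let $y_0,\dots,y_N$ be coordinates on $\PP^N$, and put
\[
Z=X\times\PP^N,\qquad \theta=\sum_if_iy_i,\qquad \Theta=\{\theta=0\},\qquad
D=G+\tfrac{n-2}{n}\Theta .
\]
We use the same letter for a divisor on $X$ and its pullback to $Z$. The
divisor $\Theta$ is a projective bundle over $X$, so it is smooth and prime. We
write the class of a $\Q$-divisor $P$ on $Z$ as $(P_X,u)$, using
$\Pic Z=\Pic X\oplus\Z$. Thus $\Theta$ has class $(B,1)$, and $D$ is ample. We
let $R$ and $M_i$ be as in section \ref{sec:graded}. In particular,
$R_1=H^0(X,G)\neq0$.

By Lemma \ref{lem:large}, $R_nR_i=R_{n+i}$ for all $i\geq1$. So $R$ is
generated in degrees at most $n$, and a presentation can be computed by
elimination.

The class of $M_i$ is
\[
\bigl(iG-K_X+t_iB,\ N+1+t_i\bigr),\qquad t_i=\frac{i(n-2)-(n-1)}n .
\]
We record three consequences.
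\begin{itemize}
\item[(M1)] For $i\geq2$ we have $t_i\geq0$. So $M_i$ is ample and
$K_X+(M_i)_X$ is large.
\item[(M2)] $M_1=G-K_Z-\frac1n\Theta$ has class
$(\frac1nL,\,N+1-\frac1n)$. It is big if and only if $L$ is big.
\item[(M3)] $-(M_0)_X=G+(n-2)(G-K_X-L)+(n-2-\frac{n-1}n)L$ is big.
\end{itemize}

The reason for introducing $\PP^N$ is the following formula. Let $\omega$ be
the torus-invariant volume form on $\PP^N$. If $P$ is integral of class
$(P_X,u)$, then $H^0(K_Z+P)$ is spanned by the sections $g\,y^\gamma\omega$ with
$g\in H^0(K_X+P_X)$, $\gamma\in\Z_{\geq1}^{N+1}$ and $|\gamma|=u$. We identify
$H^0(K_Z+P-m\Theta)$ with the subspace of multiples of $\theta^m$. On $\PP^N$,
the map $\Tr^e$ sends $y^\epsilon\omega$ to $y^{\epsilon/q}\omega$ if $q$
divides $\epsilon$, and to $0$ otherwise. Write
$\theta^m=\sum_{|\beta|=m}\theta_{m,\beta}\,y^\beta$. If $m<q$, two exponents
$\beta$ in this sum which are congruent modulo $q$ are equal. Therefore
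\begin{equation}\label{eq:extract}
\Tr^e\bigl(\theta^m\,g\,y^{q\gamma-\beta}\omega\bigr)
=\Tr^e_X(\theta_{m,\beta}\,g)\,y^\gamma\omega\qquad(0\leq m<q,\ |\beta|=m).
\end{equation}
For $m<p$, the $\theta_{m,\beta}$ are nonzero scalar multiples of the monomials
of degree $m$ in the $f_i$.

\begin{lem}\label{lem:onto}
Let $M$ be a $\Q$-divisor on $Z$ which is integral away from $\Theta$. Suppose
that $M_X$ is ample and $K_X+M_X$ is large. Then
$\Tr^eH^0(K_Z+\lceil qM\rceil)=H^0(K_Z+\lceil M\rceil)$ for all $e\geq1$.
\end{lem}

\begin{proof}
The hypotheses pass from $M$ to $pM$, so we may take $e=1$. Put
$P=\lceil M\rceil$. Then $\lceil pM\rceil=pP-m\Theta$ with $0\leq m<p$. The
divisor $K_X+pP_X-mB$ is $K_X+pM_X$ plus a nonnegative multiple of $B$, so it is
large. By Lemma \ref{lem:large}, the products $\theta_{m,\beta}\,g$ with
$g\in H^0(K_X+pP_X-mB)$ span $H^0(K_X+pP_X)$. Now apply \eqref{eq:extract} and
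(T3).
\end{proof}

\begin{prop}\label{prop:Frat}
$R$ is $F$-rational and $R_{\geq2}\subseteq\tau(R)\subseteq\m$. It is not
$F$-pure.
\end{prop}

\begin{proof}
The divisor $\lfloor iD\rfloor$ has class $(iG+uB,u)$ with
$u=\lfloor i(n-2)/n\rfloor$. By (T3), the hypothesis on $\cO_X$ and the
K\"unneth formula, it has only $H^0$ when $i\geq0$ and only top cohomology when
$i<0$. By \eqref{eq:lc}, $R$ is Cohen--Macaulay and its top local cohomology
module $H$ lives in negative degrees. The Frobenius map $H_{-i}\to H_{-pi}$ is
Serre dual to the trace
$H^0(K_Z+\lceil piD\rceil)\to H^0(K_Z+\lceil iD\rceil)$, so it is injective by
Lemma \ref{lem:onto}.

By Theorem \ref{thm:tau} and Proposition \ref{prop:maps}(a), $\tau(R)$ contains
a power of $\m$. So the tight closure of zero in $H$ has finite length. It is
preserved by Frobenius, which is injective and multiplies degrees by $p$. Hence
it is zero, and $R$ is $F$-rational (this is the argument of \cite{FW}).

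Fix $i\geq2$ and a positive multiple $j$ of $n$ with $R_j\subseteq\tau(R)$. For
$q\gg0$, (M1) and Lemma \ref{lem:large} give
\[
H^0(jD)\cdot H^0(K_Z+\lceil qM_i\rceil-jD)=H^0(K_Z+\lceil qM_i\rceil).
\]
By Lemma \ref{lem:onto}, the trace of this space is $R_i$. Since $\tau(R)$ is
stable, Proposition \ref{prop:maps}(b) shows that $R_i\subseteq\tau(R)$.

By (M3), $qM_0-M_j=(q-1)M_0-jD$ is not $\Q$-linearly equivalent to an effective
divisor for any $j\geq0$. So every $p^{-e}$-linear map on $R$ has image in
$\m$. Hence $\m$ is stable and $R$ is not $F$-pure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
It remains to determine $\tau(R)\cap R_1$. Suppose that $R_{\geq2}$ is not
stable. By Proposition \ref{prop:maps}(b), some $qM_1-M_j$ with $j\geq2$ is
$\Q$-linearly equivalent to an effective divisor. Then $L$ is big, by (M1) and
(M2). So if $L$ is not big, then $R_{\geq2}$ is stable and equals $\tau(R)$.

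Now assume that $L$ is big. We first show that $\tau(R)\cap R_1\neq0$. Take
$q=Q^k$ with $k\gg0$, and put
\[
m=(q-1)/n=(p-1)(1+Q+\dots+Q^{k-1}).
\]
Then $\lceil qM_1\rceil=q(G-K_Z)-m\Theta$, so $K_Z+\lceil qM_1\rceil$ has class
$(G+mL,\,(q-1)(N+1)-m)$. Write $(C,n-2)$ for the class of $nD$. Since $L$ is big
and $m\gg0$, there is a nonzero element
\[
g\in H^0(C)\cdot H^0(G+mL-C).
\]
For $k\gg0$, all the sections $\theta^mg\,y^{q\mathbf 1-\beta}\omega$ with
$|\beta|=m$ then lie in
\[
H^0(nD)\cdot H^0(K_Z+\lceil qM_1\rceil-nD).
\]
Here $\mathbf 1=(1,\dots,1)$. Since $R_n\subseteq\tau(R)$, Proposition
\ref{prop:maps}(b) and \eqref{eq:extract} show that $\tau(R)\cap R_1$ contains
$\Tr_X^{rk}(\theta_{m,\beta}\,g)$ for every $\beta$.

We have $\theta^m=\prod_{l<k}(\theta^{p-1})^{Q^l}$, and distinct choices of
terms in these factors give distinct monomials in $y$. So, up to nonzero
scalars, the $\theta_{m,\beta}$ include all products $\prod_{l<k}\mu_l^{Q^l}$,
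where each $\mu_l$ is a monomial of degree $p-1$ in the $f_i$. Moreover
\[
\Tr_X^{rk}\Bigl(g\prod_{l<k}\mu_l^{Q^l}\Bigr)
=\Tr_X^r\Bigl(\mu_{k-1}\cdots\Tr_X^r\bigl(\mu_1\Tr_X^r(\mu_0\,g)\bigr)\cdots\Bigr).
\]
The monomials of degree $p-1$ span $H^0((p-1)B)$ by Lemma \ref{lem:large}. Hence
they span $\F_p(X)$ over $\F_p(X)^Q$, by Lemma \ref{lem:r}(a). We can therefore
choose $\mu_0,\mu_1,\dots$ in turn so that each of the nested traces is
nonzero. This gives a nonzero element $c\in\tau(R)\cap R_1$.

Finally we apply Proposition \ref{prop:maps}(b) with $i=j=1$ and $q=Q$. We have
\[
K_Z+\lceil QM_1-D\rceil=(Q-1)(G-K_Z)-(p-1)\Theta,
\]
and the $X$-component of this class is the effective divisor $(p-1)L$. So the
products $hc$ include all $\theta^{p-1}c\,y^{Q\mathbf 1-\beta}\omega$ with
$|\beta|=p-1$. By \eqref{eq:extract}, $\tau(R)$ contains
$\Tr^r_X(c\cdot H^0((p-1)B))$. By the choice of $r$, this space is all of $R_1$.
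\end{proof}

\section{Tag systems and intervals}\label{sec:tag}

A \emph{tag system} consists of a finite alphabet with a distinguished letter
$\star$, a word $P(a)$ for each letter $a\neq\star$, and a nonempty initial word
$u$. It generates a sequence of letters $a_1,a_2,\dots$ as follows. Write down
$u$. Then, for $i=1,3,5,\dots$, append $P(a_i)$, for as long as $a_i$ has been
written and is not $\star$. The system \emph{halts} if $a_i=\star$ for some odd
$i$.

\begin{thm}[Cocke--Minsky \cite{CM}]\label{thm:CM}
From a Turing machine with a given input one can compute a tag system which
halts if and only if the machine halts.
\end{thm}

Indeed, in their simulation the unread part of the word always has at least two
letters. Each state of the machine has its own letter, which heads the word when
the machine enters that state. We take $\star$ to be the letter of the halting
state.

\emph{In this section and the next we fix a tag system.} We first recode it
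using involutions. Let $\Sigma$ be the alphabet consisting of
\begin{itemize}
\item the letters $\sigma_1$, $\sigma_2$ and $\star$;
\item letters $c_{a,l}$, for $a\neq\star$ and $1\leq l\leq3|P(a)|$;
\item three \emph{padding} letters.
\end{itemize}
Let $\Gamma$ be the free product of groups of order two with generators
$\Sigma$. A word is reduced if no two adjacent letters are equal. Words act from
left to right on three \emph{states} $0,1,2$: the letter $\sigma_j$ swaps $0$ and
$j$, and the other letters fix all states. Let $\sigma_0$ be the empty word. Put
$c_a=c_{a,1}\cdots c_{a,3|P(a)|}$ and $c_\star=\star$, and encode each letter $a$
of the tag system by the word
\[
[a]=(c_a\sigma_2c_a^{-1})(\sigma_2)(\sigma_1).
\]
The three bracketed factors are reduced palindromes of odd length. We encode
words by concatenation, without cancelling, so that $[P(a)]$ is a string of
$3|P(a)|$ palindromes.

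A \emph{loop} is a pair $\kappa=(j,c)$ consisting of a state $j$ and a letter
$c$ which fixes it. We put $w_\kappa=\sigma_jc$ and $\kappa_*=(0,\star)$. The
\emph{output} $\Pi_\kappa$ of the loop $\kappa=(0,c_{a,l})$ is the $l$-th
palindrome of $[P(a)]$. All other loops have empty output. Reading a word from a
given state produces a sequence of loops, and so produces an output. We check
directly that:
\begin{itemize}
\item[(R0)] Reading $[a]$ from state $0$ ends in state $1$. It outputs $[P(a)]$
if $a\neq\star$, and it meets $\kappa_*$ if and only if $a=\star$.
\item[(R1)] Reading $[a]$ from state $1$ ends in state $0$, outputs nothing and
does not meet $\kappa_*$.
\end{itemize}

Next we let $\Gamma$ act on the projective line. The matrix
\[
\iota=\mat1{-1}2{-1}
\]
satisfies $\iota^2=-1$, and it maps the negative reals into $(\frac12,1)$. Give
the letters of $\Sigma$ distinct integers $\nu(c)$, with the three largest going
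to the padding letters. Put
\[
U_c=\mat1{\nu(c)}01\mat1021,\qquad I_c=U_c[0,\infty]=[\nu(c),\nu(c)+\tfrac12],
\]
and let $c$ act as $U_c\iota U_c^{-1}$. Then $c$ maps the complement of $I_c$
into the interior of $I_c$. For a reduced word $w=w'c$ put
\[
U_w=w'U_c,\qquad I_w=U_w[0,\infty]=w'I_c,\qquad \iota_w=w'c\,w'^{-1}\in\Gamma .
\]
We choose the sign of $U_w\in\mathrm{SL}_2(\Z)$ so that its bottom row is
positive, which is possible because $I_w$ is bounded. All these matrices are
upper triangular modulo $2$, and $\iota_w$ acts as $U_w\iota U_w^{-1}$. The
following properties are immediate.
\begin{itemize}
\item[(I1)] If $w$ is a proper prefix of $\tilde w$, then
$I_{\tilde w}\subsetneq I_w$. If neither word is a prefix of the other, the
intervals are disjoint.
\item[(I2)] $\iota_w$ maps the complement of $I_w$ into $I_w$.
\item[(I3)] If $\gamma\in\Gamma$ and the reduced form of $\gamma w$ has the same
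last letter as $w$, then $\gamma I_w=I_{\gamma w}$.
\item[(I4)] The intervals of the prefixes of an infinite reduced word shrink to
a point.
\end{itemize}
For (I4), note that the length of $I_w$ is the reciprocal of the product of the
denominators of its endpoints. So a bounded set contains only finitely many of
these intervals of length greater than a given positive number.

No $w_\kappa$ is a prefix of another, so the intervals $I_{w_\kappa}$ are
disjoint. Choose distinct reduced words $J_\kappa$ in the padding letters, all of
the same length $\ell$, so that the intervals $I_{J_\kappa}$ lie on the line in
the \emph{opposite} order to the $I_{w_\kappa}$. Let $v_\kappa$ be $J_\kappa$
followed by $\Pi_\kappa$ up to and including its middle letter. The \emph{boxes}
$I_{w_\kappa}\times I_{v_\kappa}$ are then in decreasing position:
\begin{equation}\label{eq:decr}
(x-x')(y-y')<0\quad\text{whenever $(x,y)$ and $(x',y')$ lie in different boxes.}
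\end{equation}
Let $g$ be the reduced word obtained from $[u]$ by inserting a padding letter
before each letter.

\begin{prop}\label{prop:run}
There is a sequence of loops $\kappa_1\neq\kappa_*,\kappa_2,\dots$, with
consecutive terms distinct, which has the following properties. Put
\[
\gamma_N=\iota_{w_{\kappa_1}}\cdots\iota_{w_{\kappa_N}},\qquad
\gamma'_N=\iota_{v_{\kappa_1}}\cdots\iota_{v_{\kappa_N}} .
\]
\begin{itemize}
\item[(a)] If the tag system halts, the sequence ends at its first term equal to
$\kappa_*$. Otherwise it is infinite and avoids $\kappa_*$.
\item[(b)] $g\gamma'_{N-1}I_{v_{\kappa_N}}\subseteq\gamma_NI_{w_{\kappa_{N+1}}}$
whenever $N\geq1$ and $\kappa_{N+1}$ is defined.
\item[(c)] If the sequence is infinite, the intervals
$\gamma_NI_{w_{\kappa_{N+1}}}$ are nested and shrink to a point.
\end{itemize}
\end{prop}

\begin{proof}
We construct reduced words $W_0=g,W_1,\dots$, each a prefix of the next, such
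that $W_N$ contains at least $N+1$ padding letters. Given $W_N$, read it from
state $0$. Every padding letter gives a loop, so we meet at least $N+1$ loops.
Let $\kappa_{N+1}$ be the $(N+1)$-st, and let $W_N^-$ be the prefix of $W_N$
which ends with its letter. If $\kappa_{N+1}=\kappa_*$ we stop. Otherwise we let
$W_{N+1}$ be the reduced form of $g\gamma'_Nv_{\kappa_{N+1}}$.

Between a loop at state $j$ and the next loop, at state $j'$, the reduced word
$W_N$ must spell the reduced form of $\sigma_j^{-1}\sigma_{j'}$. Consequently
$\kappa_{N+1}\neq\kappa_N$, and $W_N^-=\gamma_Nw_{\kappa_{N+1}}$ in $\Gamma$.

We now check that the construction continues. The word $W_1=gv_{\kappa_1}$ is
already reduced. For $N\geq1$ we have $W_{N+1}=W_N\,v'^{-1}v_{\kappa_{N+1}}$,
where $v'$ is $v_{\kappa_N}$ without its last letter. The only letters which
cancel are those of the common prefix of $J_{\kappa_N}$ and $J_{\kappa_{N+1}}$,
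and this prefix has length less than $\ell$. So $W_{N+1}$ extends $W_N$, gains a
padding letter, and ends with the last letter of $v_{\kappa_{N+1}}$.

By (I3), the two intervals in (b) are $I_{W_N}$ and $I_{W_N^-}$. Thus (b) and
(c) follow from (I1) and (I4).

No letter other than a padding letter is ever cancelled. After the padding is
deleted, $W_N$ therefore becomes a prefix of
$[u]\,\Pi_{\kappa_1}\cdots\Pi_{\kappa_N}$ which contains
$[u]\,\Pi_{\kappa_1}\cdots\Pi_{\kappa_{N-1}}$. Padding letters neither change the
state nor produce output. So our procedure reads the word $[u]$ followed by its
own output, and unless it stops it eventually reads every letter of this word.
By (R0), (R1) and induction, it reads $[a_1],[a_2],\dots$ in turn, starting
$[a_i]$ in state $0$ exactly when $i$ is odd. It meets $\kappa_*$ if and only if
$a_i=\star$ for some odd $i$. This proves (a).
\end{proof}

\section{Cones invariant under reflections}\label{sec:cone}

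Let $b=(b_{ij})$ be a symmetric $m\times m$ matrix of nonnegative integers with
zero diagonal and no zero row. Define the reflection $s_i$ of $\R^m$ to be the
map which replaces $\lambda_i$ by $\sum_jb_{ij}\lambda_j-\lambda_i$ and fixes
the other coordinates. Let $e_1,\dots,e_m$ be the standard basis.

\begin{defi}
A closed convex cone $\cM\subseteq\R_{\geq0}^m$ is \emph{$b$-admissible} if it
is preserved by all the $s_i$ and contains $e_i+e_j$ whenever $b_{ij}\geq2$.
\end{defi}

\begin{thm}\label{thm:cone}
From a tag system one can compute such a matrix $b$ and a rational subspace
$V\subseteq\R^m$ with the following property. For every $b$-admissible cone
$\cM$, we have $\cM\cap V=0$ if and only if the tag system halts.
\end{thm}

The matrix $b$ will be block diagonal with two blocks, and we write vectors as
$(\lambda,\mu)$ accordingly.

The second block is $3\times3$, with all off-diagonal entries equal to $2$. For
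$\mu\in\R^3$, let $S_\mu$ be the symmetric $2\times2$ matrix whose quadratic
form takes the values $\mu_1,\mu_2,\mu_3$ at $(1,0),(0,1),(1,1)$.

\begin{lem}\label{lem:psd}
Let $\cM$ be $b$-admissible. If $(\lambda,\mu)\in\cM$, then $S_\mu$ is positive
semidefinite. Conversely, if $S_\mu$ is positive semidefinite, then
$(0,\mu)\in\cM$.
\end{lem}

\begin{proof}
We use Conway's topograph \cite[Lecture 1]{Co}. A \emph{superbase} is a triple
of vectors of $\Z^2$, taken up to sign, any two of which form a basis. Every
primitive vector lies in a superbase. Any two superbases are connected by moves
which replace $\{u_1,u_2,u_1+u_2\}$ by $\{u_1,u_2,u_1-u_2\}$. By the
parallelogram law, these moves act on the values of a quadratic form as the
three reflections do. So the orbit of $\mu$ lists the values of $S_\mu$ on all
superbases.

If $(\lambda,\mu)\in\cM$, it follows that $S_\mu$ is nonnegative on all
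primitive vectors, and so it is positive semidefinite. Conversely, the square
of a primitive integral linear form takes the values $0,1,1$ on a superbase
containing a generator of its kernel. So the corresponding vector is in the
orbit of some $e_i+e_j$. These squares generate the positive semidefinite cone
as a closed convex cone.
\end{proof}

For the first block, give the space of real $2\times2$ matrices the symmetric
bilinear form with $\langle C,C\rangle=\det C$. It is invariant under
$C\mapsto UCU'^{T}$ for $U,U'\in\mathrm{SL}_2(\R)$. For column vectors we have
\begin{equation}\label{eq:pair}
\langle\xi\eta^T,\xi'\eta'^T\rangle=\tfrac12\det(\xi,\xi')\det(\eta,\eta').
\end{equation}
Write
\[
[x,y]=\binom x1\binom y1^{T},
\]
so that $\langle[x,y],[x',y']\rangle=\frac12(x-x')(y-y')$. For a matrix $C$, let
$\varepsilon(C)$ be its lower right entry.

The matrices
\[
\rho=\mat1022\qquad\text{and}\qquad\rho^T
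\]
are orthogonal to each other, have $\langle\rho,\rho\rangle
=\langle\rho^T,\rho^T\rangle=2$, and are fixed by $C\mapsto\iota C\iota^T$. The
latter map is an isometric involution of trace zero. So the product of the
reflections in $\rho$ and $\rho^T$ is $C\mapsto-\iota C\iota^T$.

To each loop $\kappa\neq\kappa_*$ we attach the two \emph{roots}
$U_{w_\kappa}\rho\,U_{v_\kappa}^T$ and $U_{w_\kappa}\rho^TU_{v_\kappa}^T$. List
all the roots as $\rho_1,\rho_2,\dots$, and define the first block by
$b_{ij}=-\langle\rho_i,\rho_j\rangle$ for $i\neq j$.

All roots are congruent to $\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$
modulo $2$, so the $b_{ij}$ are integers. The entries of $\rho$ are nonnegative
and sum to $5$. So each root attached to $\kappa$ is a sum of five integral
matrices $\xi\eta^T$, each of which is a positive multiple of $[x,y]$ for a
corner $(x,y)$ of the box of $\kappa$. In particular $\varepsilon(\rho_i)>0$. By
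\eqref{eq:decr} and \eqref{eq:pair}, $b_{ij}\geq25/2$ when $\rho_i$ and $\rho_j$
belong to different loops, and $b_{ij}=0$ when they belong to the same loop.

The map $\pi(\lambda)=\sum\lambda_i\rho_i$ intertwines $s_i$ with the reflection
$C\mapsto C-\langle C,\rho_i\rangle\rho_i$. Let $r_\kappa$ be the product of the
two reflections attached to $\kappa$. We use the same symbol for its action on
vectors $\lambda$ and on matrices.

\begin{lem}\label{lem:pingpong}
Let $\kappa\neq\kappa_*$, and let $(x,y)$ lie in the box of a loop other than
$\kappa$. Then $r_\kappa[x,y]$ is a positive multiple of
$[\iota_{w_\kappa}x,\iota_{v_\kappa}y]$, and the point
$(\iota_{w_\kappa}x,\iota_{v_\kappa}y)$ lies in the box of $\kappa$.
\end{lem}

\begin{proof}
The last statement is (I2). By the formula for the product of the two
reflections, $r_\kappa[x,y]$ is some multiple of
$[\iota_{w_\kappa}x,\iota_{v_\kappa}y]$. By \eqref{eq:decr}, $[x,y]$ pairs
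negatively with both roots of $\kappa$. So $r_\kappa[x,y]$ is $[x,y]$ plus a
positive combination of these roots, and $\varepsilon(r_\kappa[x,y])>0$.
\end{proof}

The word $g$ ends in $\sigma_1$, so its pole $g^{-1}(\infty)$ lies in
$I_{\sigma_1}$. This interval is to the left of all the $I_{v_\kappa}$. We can
therefore lift $g$ to a matrix in $\mathrm{SL}_2(\Z)$, again called $g$, such
that
\begin{equation}\label{eq:conic}
g\,[y,y]\text{ is a positive multiple of }[gy,y]
\qquad\text{for all }y\in\textstyle\bigcup_\kappa I_{v_\kappa}.
\end{equation}
We define
\[
V=\{(\lambda,\mu)\mid\pi(\lambda)=gS_\mu\}.
\]

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We use the notation of Proposition \ref{prop:run}, and put
$\mathbf r_N=r_{\kappa_1}\cdots r_{\kappa_N}$.

Suppose that the system does not halt. For each $N\geq1$, choose roots
$\rho_i,\rho_j$ belonging to two distinct loops other than $\kappa_N$. Let
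$\lambda^{(N)}$ be the positive multiple of $\mathbf r_N(e_i+e_j)$ with
$\varepsilon(\pi(\lambda^{(N)}))=1$. Then $(\lambda^{(N)},0)\in\cM$. By Lemma
\ref{lem:pingpong}, $\pi(\lambda^{(N)})$ is a convex combination of matrices
$[x,y]$ with
\[
x\in\gamma_{N-1}I_{w_{\kappa_N}},\qquad
y\in\gamma'_{N-1}I_{v_{\kappa_N}}\subseteq I_{v_{\kappa_1}}.
\]
By Proposition \ref{prop:run}(b) and (c), the points $x$ and $gy$ converge
uniformly to a common limit as $N\to\infty$. So $\pi(\lambda^{(N)})$ converges to
$[gy^*,y^*]$ for some $y^*\in I_{v_{\kappa_1}}$. The vectors $\lambda^{(N)}$ are
bounded, because they are nonnegative and every $\varepsilon(\rho_i)$ is
positive. Let $\lambda$ be a limit point. Then $(\lambda,0)\in\cM$, and
$\lambda\neq0$. By \eqref{eq:conic}, $\pi(\lambda)=gS_\mu$ with $S_\mu$ positive
semidefinite. Lemma \ref{lem:psd} now gives $(\lambda,\mu)\in\cM\cap V$.

Suppose that the system halts, with $\kappa_{N+1}=\kappa_*$. Pick
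$y_0\in I_{v_{\kappa_*}}$, and put $y=\gamma'_Ny_0$ and $x_0=\gamma_N^{-1}gy$. By
(I2), $y\in\gamma'_{N-1}I_{v_{\kappa_N}}\subseteq I_{v_{\kappa_1}}$. So
$x_0\in I_{w_{\kappa_*}}$, by Proposition \ref{prop:run}(b). Thus $(x_0,y_0)$
lies in the box of $\kappa_*$, to which no root is attached. By
\eqref{eq:decr}, the matrix $C=[x_0,y_0]$ satisfies
$\langle\rho_i,C\rangle<0$ for all $i$. By Lemma \ref{lem:pingpong} and
\eqref{eq:conic}, $\mathbf r_NC=gS'$ with $S'$ positive semidefinite.

Now let $(\lambda,\mu)\in\cM\cap V$. The matrix $S_\mu$ is positive semidefinite
by Lemma \ref{lem:psd}. Hence, by \eqref{eq:pair},
\[
\bigl\langle\pi(\mathbf r_N^{-1}\lambda),C\bigr\rangle
=\langle gS_\mu,gS'\rangle=\langle S_\mu,S'\rangle\geq0 .
\]
But $\mathbf r_N^{-1}\lambda$ has nonnegative entries, and every root pairs
negatively with $C$. So $\lambda=0$, and then $\mu=0$.
\end{proof}

\section{Valuations and a Frobenius split variety}\label{sec:variety}

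\emph{In this section $b$ is any $m\times m$ matrix as at the start of section
\ref{sec:cone}.}

Let $\K=\F_p(t_i^+,t_i^-\mid1\leq i\leq m)$ be a field of rational functions in
$2m$ variables, and let $\mathcal L=\K[x_1^{\pm1},\dots,x_m^{\pm1}]$. For
$\epsilon=\pm$, put
\[
x^{b_i}=\prod_jx_j^{b_{ij}},\qquad h_i^\epsilon=x^{b_i}-t_i^\epsilon .
\]
The $h_i^\epsilon$ are pairwise coprime irreducible elements of $\mathcal L$,
and $h_i^\epsilon$ does not involve $x_i$. Let $v_i^\epsilon$ be the order
valuation of the two-dimensional regular local ring obtained by localizing
$\K[x_i^{\epsilon1},x_j^{\pm1}\ (j\neq i)]$ at $(x_i^{\epsilon1},h_i^\epsilon)$.
Explicitly, if $f=\sum_kf_kx_i^k$ with the $f_k$ independent of $x_i$, then
\[
v_i^\epsilon(f)=\min_k\bigl(\epsilon k+\ord_{h_i^\epsilon}f_k\bigr).
\]
Put $v_i=v_i^++v_i^-$, which vanishes on the units of $\mathcal L$, and define
\[
\cM_b=\Bigl\{\lambda\in\R_{\geq0}^m\ \Big|\ \sum_i\lambda_iv_i(f)\leq0
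\text{ for all nonzero }f\in\mathcal L\Bigr\}.
\]

\begin{prop}\label{prop:adm}
The cone $\cM_b$ is $b$-admissible.
\end{prop}

\begin{proof}
It is clearly closed and convex. Let $d_i$ be the difference between the largest
and smallest exponents of $x_i$ in $f$. Suppose that $b_{ij}\geq2$. Then
$\ord_{h_i^\epsilon}f_k\leq d_j/2$ for every nonzero $f_k$. Using the two extreme
values of $k$, we get $v_i(f)\leq d_j-d_i$. By symmetry, $v_i(f)+v_j(f)\leq0$. So
$e_i+e_j\in\cM_b$.

Let $\cV$ be the set of valuations consisting of the $v_i^\pm$ and of the
$\ord_P$, where $P$ runs over the irreducible elements of $\mathcal L$ up to
units. Call $\delta:\cV\to\R$ a \emph{weight} if
$\sum_{v\in\cV}\delta(v)v(f)=0$ for all $f\in\K(x)^*$. Taking $f=x_i$ shows that
$\delta(v_i^+)=\delta(v_i^-)$, and we call this number $\lambda_i$. Taking $f=P$
shows that
\[
\delta(\ord_P)=-\sum_i\lambda_iv_i(P).
\]
Conversely, these formulas define a weight for every $\lambda\in\R^m$. So
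$\cM_b$ is the set of nonnegative weights. We have $v_i(h_i^\epsilon)=1$ and
$v_j(h_i^\epsilon)=-b_{ij}$ for $j\neq i$, so that
\begin{equation}\label{eq:weight}
\delta(\ord_{h_i^\pm})=\sum_jb_{ij}\lambda_j-\lambda_i .
\end{equation}

Fix $i$, put $u=h_i^-/h_i^+$, and introduce new coordinates
\[
\tilde x_i=ux_i,\quad\tilde t_i^{\,\pm}=t_i^\mp,\qquad
\tilde x_j=x_j,\quad\tilde t_j^{\,+}=t_j^+(t_i^-/t_i^+)^{b_{ji}},\quad
\tilde t_j^{\,-}=t_j^-\quad(j\neq i).
\]
The substitution $(x,t)\mapsto(\tilde x,\tilde t)$ is an automorphism of $\K(x)$
which preserves $\K$. We claim that the set $\tilde\cV$ defined by the new
coordinates is $\cV$.

The two Laurent polynomial rings agree after inverting $h_i^+h_i^-$. So their
irreducible elements other than $h_i^\pm$ define the same valuations. The
explicit formula shows that
\[
v_i^\pm=\widetilde{\ord}_{h_i^\pm},\qquad\tilde v_i^{\,\pm}=\ord_{h_i^\mp}.
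\]
Now let $j\neq i$. The function $u$ is independent of $x_i$, and it is a unit at
the generic point of $\{x_j^{\epsilon1}=h_j^\epsilon=0\}$. So the change of
coordinates is a local isomorphism at that point. If $b_{ij}=0$, then
$\tilde h_j^\epsilon=h_j^\epsilon$. If $b_{ij}>0$, then $u$ restricts to the
constant $t_i^-/t_i^+$ on $x_j=0$ and to $1$ on $x_j=\infty$. By our choice of
$\tilde t_j^{\,\pm}$, the ideals $(x_j^{\epsilon1},h_j^\epsilon)$ and
$(x_j^{\epsilon1},\tilde h_j^\epsilon)$ agree in the local ring in both cases.
Hence $\tilde v_j^{\,\epsilon}=v_j^\epsilon$, and the claim follows.

A nonnegative weight with coordinates $\lambda$ is thus also a nonnegative
weight for $\tilde\cV$. By \eqref{eq:weight}, its coordinates there are
$s_i\lambda$. The cone defined by $(\tilde x,\tilde t)$ is again $\cM_b$, so
$s_i\cM_b\subseteq\cM_b$.
\end{proof}

\begin{thm}\label{thm:variety}
From $b$ and a rational subspace $V\subseteq\R^m$ one can compute a smooth
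projective Frobenius split variety $X$ over $\F_p$, with $H^i(X,\cO_X)=0$ for
$i>0$, and an effective divisor $L$ on $X$, such that $L$ is big if and only if
$\cM_b\cap V=0$.
\end{thm}

\begin{proof}
Let $\mathbb T$ be the torus over $\F_p$ with the $3m$ coordinates $x_i,t_i^\pm$.
The characters $\chi_i^\epsilon=x^{b_i}/t_i^\epsilon$ are primitive. Start with
the fan of $(\PP^1)^{3m}$, cut it by the hyperplanes $(\chi_i^\epsilon)^\perp$,
subdivide it barycentrically, and resolve it by star subdivisions
\cite[Chapter 11]{CLS}. This produces a smooth projective toric variety $Y_0$ in
which the divisors $D_i^\epsilon=\{x_i^{\epsilon1}=0\}$ coming from
$(\PP^1)^{3m}$ are pairwise disjoint, and on which every $\chi_i^\epsilon$
extends to a morphism to $\PP^1$.

Over $\mathbb G_m$, this morphism is the projection from a product with a smooth
toric variety. So $D_i^\epsilon\cap\{\chi_i^\epsilon=1\}$ is smooth and
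irreducible of codimension two, and it lies in no other boundary divisor. Let
$Y$ be the blow-up of $Y_0$ along these $2m$ disjoint centres. The exceptional
divisors $E_i^\epsilon$ define the valuations $v_i^\epsilon$. Let $\Delta$ be the
strict transform of the toric boundary, and put $E=\sum_i(E_i^++E_i^-)$. The
invariant volume form of $\mathbb T$ has divisor $-\Delta$ on $Y$. The divisor
$\Delta+E$ is big, since the boundary of $Y_0$ supports an ample divisor.

Let $\Lambda$ be the group of divisors generated by the components of $\Delta$
and by the divisors $E(c)=\sum c_iE_i^+$ with $c\in V^\perp\cap\Z^m$. We claim
that $\Lambda$ contains a big divisor if and only if $\cM_b\cap V=0$.

Suppose that $\Lambda$ contains a big divisor. Then it contains a divisor
$E(c)+\Delta'$, with $\Delta'$ supported on $\Delta$, such that
$\dv f+E(c)+\Delta'\geq E$ for some $f\ne0$. This $f$ is regular on $\mathbb T$,
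so $f\in\mathcal L$, and $v_i(f)+c_i\geq2$ for all $i$. For
$\lambda\in\cM_b\cap V$ we obtain
\[
0\geq\sum_i\lambda_iv_i(f)=\sum_i\lambda_i(v_i(f)+c_i)\geq2\sum_i\lambda_i ,
\]
so $\lambda=0$.

Conversely, suppose that $\cM_b\cap V=0$. Consider the convex cone generated by
$V^\perp$, the $e_i$, and the vectors $(-v_i(f))_i$ with $0\neq f\in\mathcal L$.
Its dual cone is $\cM_b\cap V$, so it is all of $\R^m$. Write $(-1,\dots,-1)$ as
a nonnegative rational combination of finitely many rational generators, and
clear denominators. Since the $v_i$ are additive on products, we find
$f\in\mathcal L$ and $c\in V^\perp\cap\Z^m$ with $v_i(f)+c_i\geq2$ for all $i$.
After multiplying $f$ by a unit of $\mathcal L$, we may assume that it is regular
on $\mathbb T$ and that $v_i^-(f)=1$ for all $i$. Then
$\dv f+E(c)+k\Delta\geq\Delta+E$ for $k\gg0$, so $E(c)+k\Delta$ is big. This
proves the claim.

Choose generators $\Lambda_1,\dots,\Lambda_s$ of $\Lambda$. Let $X$ be the
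projective bundle of quotients of
\[
\cO_Y\oplus\bigoplus_j\bigl(\cO_Y(\Lambda_j)\oplus\cO_Y(-\Lambda_j)\bigr),
\]
and let $L\in|\cO_X(1)|$ be the divisor given by the first summand. Fix an ample
divisor $A$ on $Y$ such that $L+A$ is ample on $X$. Then $L$ is big if and only
if $H^0(X,kL-2A)\neq0$ for some $k\geq1$. These spaces are direct sums of the
spaces $H^0(Y,\Lambda'-2A)$ with $\Lambda'\in\Lambda$, and every $\Lambda'$
occurs for large $k$. So $L$ is big if and only if $\Lambda$ contains a big
divisor.

The higher cohomology of the structure sheaf vanishes on $Y_0$, and it is
unchanged by smooth blow-ups and projective bundles. Finally, $X$ contains the
torus $\mathbb T\times\mathbb G_m^{2s}$ as an open set. The invariant volume form
$\Omega$ of this torus has no zeros on $X$: its divisor is minus the sum of the
pullback of $\Delta$ and the coordinate hyperplanes of the bundle. So
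$\Omega^{1-p}$ is a regular section of $\omega_X^{1-p}$. This section defines the
standard Frobenius splitting of the torus, which therefore extends to $X$
\cite[\S1.3]{BK}.
\end{proof}

\section{The main theorem and applications}\label{sec:main}

\begin{thm}\label{thm:main}
Let $p$ be any prime. From a Turing machine with a given input one can compute a
presentation of a positively graded $F$-rational domain $R$ over $\F_p$, with an
isolated singularity and with $R_1\neq0$, such that
\[
\tau(R)=R_{\geq1}\ \text{ if the machine halts},\qquad
\tau(R)=R_{\geq2}\ \text{ if it does not}.
\]
In particular, no algorithm computes the test ideals of these rings, or decides
whether their test ideal is the homogeneous maximal ideal.
\end{thm}

\begin{proof}
Theorem \ref{thm:CM} gives a tag system, and Theorem \ref{thm:cone} turns it into
a pair $(b,V)$. By Proposition \ref{prop:adm}, the machine halts if and only if
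$\cM_b\cap V=0$. By Theorem \ref{thm:variety}, this happens if and only if $L$
is big on $X$. Now apply Theorem \ref{thm:ring}.
\end{proof}

Taking any nonzero element of $R_1$, we obtain the following.

\begin{cor}
No algorithm decides whether a given homogeneous element of a graded
$F$-rational domain over $\F_p$ is a test element.
\end{cor}

We next return to the setting of \cite[section 4]{K}. Write $R=S/I$ with $S$ a
graded polynomial ring, and let $E$ be the injective hull of the residue field
of $R$. The $p^e$-linear maps on $E$, like the $p^{-e}$-linear maps on $R$, are
given by the elements $u\in(I^{[q]}:I)$, taken in the completion of $S$ in the
first case. For an ideal $J\supseteq I$, the map given by $u$ preserves
$\operatorname{ann}_EJ$, respectively $J/I$, if and only if
$uJ\subseteq J^{[q]}$ \cite{F,K}. For any one Frobenius action, this is a finite
computation. It is not so for all the actions together.

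\begin{cor}
No algorithm decides, given homogeneous ideals $I\subseteq J$ in a positively
graded polynomial ring over $\F_p$, whether
\[
(I^{[q]}:I)\subseteq(J^{[q]}:J)\qquad\text{for all powers $q$ of $p$}.
\]
Equivalently, no algorithm decides whether $\operatorname{ann}_EJ$ is preserved
by every Frobenius action on $E$. When the inclusion fails, the first $q$ at
which it fails is not bounded by any computable function of $I$ and $J$.
\end{cor}

\begin{proof}
Take $R=S/I$ as in Theorem \ref{thm:main}, and take $J/I=R_{\geq2}$. The
inclusions say that $R_{\geq2}$ is stable. By Theorem \ref{thm:tau}, this holds
if and only if $\tau(R)=R_{\geq2}$, that is, if and only if the machine does not
halt. Each single inclusion can be tested, so a computable bound would give an
algorithm.
\end{proof}

Finally, Ajit \cite[Theorem 1.1 and Corollary 1.2]{A2} proved that the big test
ideal of a normal $F$-finite domain is the image of a single $p^{-e}$-linear map,
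and that it is the test ideal of the boundary attached to that map. The image of
a given map can be computed, so Theorem \ref{thm:main} shows that this existence
theorem cannot be made effective.

\begin{cor}
No algorithm produces, for each normal graded domain $R$ over $\F_p$, a
$p^{-e}$-linear map on $R$ whose image is $\tau(R)$.
\end{cor}

The rings of Theorem \ref{thm:main} are never $F$-pure, by Proposition
\ref{prop:Frat}. Since $F$-purity is decidable by Fedder's criterion \cite{F}, a
proof that $F$-regularity is undecidable would need $F$-pure examples. We do not
know whether such examples exist.

\end{document}
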